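\documentclass{article}
\usepackage{a4wide,amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{Theorem}{\sc Theorem}[section]
\newtheorem{Corollary}[Theorem]{\sc Corollary}
\newtheorem{Proposition}[Theorem]{\sc Proposition}
\newtheorem{Lemma}[Theorem]{\sc Lemma}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Fp}{\overline{\mathbb F}_p}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}
\DeclareMathOperator{\Hom}{Hom}
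\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\ND}{ND}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\coker}{coker}

\begin{document}

\title{Bridgeland stability conditions on proper algebraic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine which proper algebraic spaces over an algebraically closed field carry a geometric Bridgeland stability condition with the full support property and a mass-Hom bound. They are exactly the spaces with a numerically ample divisor, in a sense extending Mumford's intersection theory on normal surfaces. The stability conditions are lifted from a projective reduction modulo $p$. This gives non-projective examples in every dimension at least two.
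\end{abstract}

\section*{Introduction}

Let $X$ be a proper algebraic space over an algebraically closed field $k$. It may be reducible or non-reduced, and it need not have any non-trivial line bundle. It can still have many divisor classes in the following weak sense. A \emph{numerical divisor} on $X$ is a homomorphism $H\colon Z_1(X)\to \QQ$ whose pullback to every smooth projective variety mapping to $X$ is given by intersection with a $\QQ$-divisor. On a normal surface these are the Weil $\QQ$-divisors, acting on curves by Mumford's product. For an integral closed subspace $V\subset X$ the number $H^{\dim V}.V$ can be computed on an alteration of $V$. We call $H$ \emph{numerically ample} if this number is positive whenever $\dim V>0$, and we call $X$ \emph{numerically projective} if it has such a divisor.

Pairing coherent sheaves with perfect complexes and numerical divisors defines a finite rank quotient $\Lambda_X$ of the Grothendieck group $K_0(X)$ (see Subsection \ref{lattice}). For a smooth variety it is the numerical Grothendieck group, and for a normal surface it is the lattice used by A. Langer in \cite{La}. A stability condition on $D^b(X)$ has the \emph{full support property} if it has the support property with respect to $\Lambda_X$. It is \emph{geometric} if all skyscraper sheaves $\cO_x$ are stable of the same phase. Following \cite{HLR}, it has a \emph{mass-Hom bound} if for every perfect complex $P$ the dimension of $\Hom(P,E)$ is at most a constant times the mass of $E$.

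\begin{Theorem}\label{main}
Let $X$ be a connected proper algebraic space over an algebraically closed field. The following conditions are equivalent:
\begin{enumerate}
\item[\rm (1)] $X$ is numerically projective;
\item[\rm (2)] $D^b(X)$ has a geometric stability condition with the full support property and a mass-Hom bound.
\end{enumerate}
If $\dim X\le 2$, or if $X$ is a smooth variety, then the mass-Hom bound can be omitted from {\rm (2)}.
\end{Theorem}

Two cases of the implication $(1)\Rightarrow(2)$ were known. Langer \cite[Theorem 0.2]{La} constructed geometric stability conditions with the full support property on normal proper surfaces, by tilting and a Bogomolov inequality. In higher dimension, C. Li \cite{Li} constructed stability conditions on smooth complex projective varieties. This was extended to all projective schemes, with mass-Hom bounds, by Li, Liu, Liu, Macr\`i, Perry, Stellari and Zhao \cite{LLL}, and Y. Cheng \cite{Ch} deduced the support property for the numerical Grothendieck group. These constructions start from an embedding into a projective space. We know of no earlier construction of geometric stability conditions on non-projective varieties of dimension greater than two.

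We use the projective case as an input, and reach it in two steps. First we show that a numerically projective space becomes projective after reduction to a finite field. For normal surfaces this goes back to M. Artin \cite{Ar}, and our argument is in the spirit of S. Keel's work \cite{Ke}. The ample line bundle so obtained usually does not lift back. The second step shows that stability conditions always do.

\begin{Theorem}\label{lifting}
Let $\cX$ be a flat proper algebraic space over a complete discrete valuation ring, with generic fibre $X_K$ and special fibre $\iota\colon X_0\to\cX$. Every stability condition $(Z_0,\cP_0)$ on $D^b(X_0)$ induces a stability condition $(Z,\cP)$ on $D^b(X_K)$, with
$$Z(\cE_K)=Z_0(\iota^*\cE),\qquad \cP(\phi)=\{\cE_K:\ \cE\in D^b(\cX),\ \iota^*\cE\in\cP_0(\phi)\}.$$
\end{Theorem}

The proof applies Langton's elementary modifications \cite{Lan} to a model of minimal mass. The idea of deforming stability conditions away from a special fibre is not ours. Work on this subject by Li, Macr\`i, Perry, Stellari and Zhao is announced in \cite{LMPSZ} as being in preparation. We have not seen it, and it may overlap with Theorem \ref{lifting}.

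For $(2)\Rightarrow(1)$ we show that the divisor class of Bayer and Macr\`i \cite{BM} is numerically ample. The passage from a mass-Hom bound to a Seshadri type inequality was used by Nuer, Tajakka and Tirabassi \cite{NTT} for moduli spaces of objects on smooth complex projective varieties. We follow the same outline, with a different proof of the estimate for the mass. Related projectivity criteria for algebraic spaces can be found in \cite{Ko2}.

\begin{Corollary}\label{examples}
Geometric stability conditions with the full support property
\begin{enumerate}
\item[\rm (a)] exist on every connected algebraic space that is finite over a product of normal proper surfaces (schemes or not) and a projective scheme;
\item[\rm (b)] exist on a smooth proper variety if and only if it is projective;
\item[\rm (c)] do not exist on some integral proper surfaces.
\end{enumerate}
In particular, over $\CC$ they exist on non-projective normal varieties of every dimension $\ge 2$, and on normal varieties with trivial Picard group of every even dimension.
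\end{Corollary}

By (c), normality cannot simply be dropped from Langer's theorem; Theorem \ref{main} gives the exact condition that replaces it. We do not know whether the mass-Hom bound can be omitted from (2) in general. We make no claim about non-geometric stability conditions, or about base fields that are not algebraically closed.

\medskip

Section 1 collects basic facts on numerical divisors and stability conditions. Projective reductions and the lattice $\Lambda_X$ are constructed in Section 2. Theorem \ref{lifting} is proved in Section 3, and the two implications of Theorem \ref{main} in Sections 4 and 5.

\subsection*{Notation.}

Throughout, $X$ is a proper algebraic space over an algebraically closed field $k$. Points of $X$ are closed, curves are integral, and varieties are integral schemes. We write $D^b(X)$ for the bounded derived category of coherent sheaves, and $D^{\le 0}$, $D^{\ge 0}$, $\cH^j$ refer to the standard t-structure. Functors between derived categories are derived. For the foundations of derived categories of algebraic spaces we refer to \cite{SP}.

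\section{Preliminaries}

\subsection{Numerical divisors}

A \emph{test morphism} is a morphism $f\colon Y\to X$, where $Y$ is a finite disjoint union of smooth projective varieties. By Chow's lemma and \cite{dJ}, every integral closed subspace $V\subset X$ is the image of a generically finite test morphism with connected source, which we call an \emph{alteration} of $V$. So surjective test morphisms exist. If $f$ is surjective, then every such $V$ is the image of a subvariety of $Y$ of the same dimension. Hence $f_*$ is surjective on $Z_1\otimes\QQ$ and, by d\'evissage, on $K_0\otimes\QQ$.

A homomorphism $H\colon Z_1(X)\to\QQ$, written $\gamma\mapsto H.\gamma$, is a \emph{numerical divisor} if for every test morphism $f$ there is a class $f^*H\in N^1(Y)_\QQ$ with $f^*H.\gamma=H.f_*\gamma$ for all $\gamma\in Z_1(Y)$. Numerical divisors form a vector space $\ND(X)$. It is finite dimensional, since $f^*$ is injective for surjective $f$. It contains the first Chern classes of perfect complexes, and it is contravariant in $X$.

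\begin{Lemma}\label{one-test}
It is enough to check the above condition for one surjective test morphism $f$. If $X$ is a smooth variety, then $\ND(X)=N^1(X)_\QQ$.
\end{Lemma}

\begin{proof}
Let $f_1\colon Y_1\to X$ be a morphism from a smooth proper variety and put $\lambda=H\circ f_{1*}$. Altering a suitable subvariety of $Y\times_XY_1$, we get an alteration $h\colon Y'\to Y_1$ and $L'\in N^1(Y')_\QQ$ with $\lambda(h_*\gamma')=L'.\gamma'$ for all $\gamma'$. If $\varphi$ is a rational function on a surface in $Y_1$, then a positive multiple of $\operatorname{div}\varphi$ is the pushforward of a principal divisor on a surface in $Y'$. So $\lambda$ factors through rational equivalence, and
$$\deg h\cdot\lambda(\gamma)=\lambda(h_*h^*\gamma)=L'.h^*\gamma=h_*L'.\gamma .$$
This proves both assertions.
\end{proof}

Applying the lemma to a resolution, we see that on a normal surface $\ND(X)$ is the space of Weil $\QQ$-divisors modulo the radical of Mumford's product.

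\subsection{Numerical ampleness}

Let $H\in \ND(X)_\RR$, and let $f\colon Y\to V$ be an alteration of an integral closed subspace of dimension $n>0$. We put $H^n.V=(f^*H)^n/\deg f$. This is independent of $f$, because any two alterations are dominated by a third. We say that $H$ is \emph{nef} if it is non-negative on curves, and \emph{numerically ample} if $H^n.V>0$ for all such $V$.

\begin{Lemma}\label{ample}
A class $H\in\ND(X)_\RR$ is numerically ample if and only if there are a test morphism $f\colon Y\to X$ and an effective $\QQ$-divisor $D$ on $Y$ such that $f^*H-D$ is ample and $f(Y\setminus \Supp D)=X$. In particular, numerically ample classes form an open cone, and $X$ is numerically projective if this cone is non-empty.
\end{Lemma}

\begin{proof}
Let $H$ be numerically ample and let $f_V\colon Y_V\to V$ be an alteration with $\dim V>0$. Then $f_V^*H$ is nef and big, so $f_V^*H-D_V$ is ample for some effective $\QQ$-divisor $D_V$. The set $f_V(\Supp D_V)$ has smaller dimension than $V$. We apply this to the components of $X$, then to the components of the sets $f_V(\Supp D_V)$, and so on. The disjoint union of the $Y_V$ and of finitely many points is the required $Y$.

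Conversely, put $A=f^*H-D$. Every $V$ is the image of a subvariety $V'\not\subset \Supp D$ of the same dimension $n$. The case $n=1$ shows that $f^*H$ is nef. Then $(f^*H)^{j-1}A^{n-j}D.V'\ge0$ for $1\le j\le n$, whence $(f^*H)^n.V'\ge A^n.V'>0$.
\end{proof}

\subsection{Stability conditions}

A \emph{stability condition} $\sigma=(Z,\cP)$ consists of a central charge and a slicing as in \cite{Br}. We always require the support property with respect to some homomorphism $v$ from $K_0$ to a lattice of finite rank: $Z$ factors through $v$, and $\|v(E)\|\le c|Z(E)|$ for a constant $c$ and all semistable $E$. If $A_1,\dots,A_n$ are the Harder--Narasimhan (HN) factors of $E$, we write $\phi^+(E)$ and $\phi^-(E)$ for their largest and smallest phase, and $m(E)=\sum|Z(A_j)|$ for the \emph{mass}. We use two facts.
\begin{itemize}
\item[(F)] Objects of bounded mass have a bounded number of HN factors, and the charges of these factors lie in a finite set. The abelian categories $\cP(\phi)$ have finite length.
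\item[(T)] For a distinguished triangle $E'\to E\to E''$ we have $m(E)\le m(E')+m(E'')$.
\end{itemize}
The first follows at once from the support property, and the second is \cite[Proposition 3.3]{Ik}.

The following is \cite[Theorems 6.2 and 7.5]{LLL} together with \cite[Corollary 2.3]{Ch}. The assertion on the charge holds because the stability condition is pulled back from a projective space.

\begin{Theorem}\label{projective}
Let $M$ be an ample line bundle on a projective scheme $X_0$ over an algebraically closed field. Then $D^b(X_0)$ has a geometric stability condition $(Z_0,\cP_0)$ with a mass-Hom bound, such that $Z_0(E)$ depends only on the Hilbert polynomial of $E$ with respect to $M$. For every perfect complex $P$ there is a constant $c_P$ with $|\chi(P\otimes E)|\le c_P|Z_0(E)|$ for all semistable $E$.
\end{Theorem}

\section{Reduction modulo $p$}

\subsection{Specialization of complexes}\label{specialization}

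Let $R$ be a complete discrete valuation ring with uniformizer $t$, fraction field $K$ and residue field $\kappa$. Let $\cX$ be a flat proper algebraic space over $R$, with special fibre $\iota\colon X_0\to\cX$. Every $E\in D^b(X_K)$ has a \emph{model}, i.e., an object $\cE\in D^b(\cX)$ with $\cE_K\simeq E$. We call $\iota^*\cE\in D^b(X_0)$ its \emph{reduction}. Since $X_0$ is a principal Cartier divisor, for $B\in D^b(X_0)$ the counit fits into the standard triangle
\begin{equation}\label{counit}
B[1]\to\iota^*\iota_*B\to B .
\end{equation}
So $\iota^*\iota_*=0$ on $K_0(X_0)$, and by the localization sequence $\spe[E]=[\iota^*\cE]$ defines a homomorphism $\spe\colon K_0(X_K)\to K_0(X_0)$. It preserves Euler characteristics. It commutes with pushforward along morphisms of flat proper $R$-spaces, and with tensoring by perfect complexes on $\cX$.

For $\cE,\cF\in D^b(\cX)$ the $R$-module $\Hom(\cE,\cF)$ is finite, and its quotient by $t$ embeds into $\Hom(\iota^*\cE,\iota^*\cF)$. Therefore
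\begin{equation}\label{semicont}
\dim_K\Hom(\cE_K,\cF_K)\le\dim_\kappa\Hom(\iota^*\cE,\iota^*\cF).
\end{equation}

Suppose that $\kappa$ is algebraically closed, and let $\Omega$ be an algebraic closure of $K$. The integral closure $R'$ of $R$ in a finite extension $K'\subset\Omega$ is a complete discrete valuation ring, and $\cX_{R'}$ has the same special fibre $X_0$. Base change from $R'$ to a larger such ring does not change reductions. As $D^b(X_\Omega)$ is the colimit of the categories $D^b(X_{K'})$, we can speak of models and reductions of its objects, and we obtain $\spe\colon K_0(X_\Omega)\to K_0(X_0)$.

\subsection{Projective reductions}

\begin{Lemma}\label{descent-line}
Let $f\colon Y\to X$ be a surjective test morphism over $\Fp$, and let $L$ be a line bundle on $Y$. If $p_1^*L\otimes p_2^*L^{-1}$ is numerically trivial on $Y\times_XY$, then $L^n\simeq f^*M$ for some $n>0$ and some line bundle $M$ on $X$.
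\end{Lemma}

\begin{proof}
A numerically trivial line bundle on a projective scheme over $\Fp$ is torsion (see \cite[Lemma 2.16]{Ke}). So, after replacing $L$ by a power, there is an isomorphism $\psi\colon p_1^*L\to p_2^*L$. Its failure to be a cocycle is a unit of $H^0(Y\times_XY\times_XY,\cO)$. This is a finite $\Fp$-algebra, so the unit has finite order. Passing to another power, we can assume that $\psi$ is a descent datum.

By \cite[Theorem 4.1]{BS}, vector bundles on perfect schemes satisfy descent for v-covers, in particular for perfections of proper surjections. Applying this \'etale locally on $X$, we descend $L$ to the perfection $X_{\rm perf}$. Since $X_{\rm perf}$ is the limit of $X$ along Frobenius, $\Pic X_{\rm perf}=(\Pic X)[1/p]$, and similarly for $Y$. The lemma follows.
\end{proof}

\begin{Proposition}\label{reduction}
Let $f\colon Y\to X$ be a surjective test morphism. Let $H_1,\dots,H_\rho\in\ND(X)$ be such that each $f^*H_j$ is the class of a line bundle $L_j$, and let $P_1,\dots,P_r$ be perfect complexes on $X$. Then there exist
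\begin{enumerate}
\item[\rm (a)] a complete discrete valuation ring $R$ with algebraically closed residue field, and an embedding of $k$ into the algebraic closure $\Omega$ of its fraction field;
\item[\rm (b)] a morphism $\cY\to\cX$ of flat proper $R$-spaces, line bundles on $\cY$ and perfect complexes on $\cX$, which over $\Omega$ are the base changes of $f$, $L_j$ and $P_i$; we write $f_0$, $L_{j,0}$ and $P_{i,0}$ for their reductions;
\item[\rm (c)] an integer $n>0$ and line bundles $M_j$ on $X_0$ with $f_0^*M_j\simeq L_{j,0}^n$.
\end{enumerate}
If $H_1$ is numerically ample and $f$ is as in Lemma \ref{ample} for $H_1$, then we can take $M_1$ ample.
\end{Proposition}

\begin{proof}
The line bundles $N_j=p_1^*L_j\otimes p_2^*L_j^{-1}$ are numerically trivial on $W=Y\times_XY$, because $fp_1=fp_2$. Choose a surjective test morphism $W'\to W$. On $W'$ a power of each $N_j$ is algebraically equivalent to zero. All the data, including these algebraic equivalences, are defined over a finitely generated subring $A\subset k$. After localizing $A$, the models of $X$ and $Y$ are flat and proper, and the following holds on all geometric fibres: $Y$ is smooth and projective, $Y\to X$ and $W'\to W$ are surjective, and $N_j$ is numerically trivial on $W'$, hence on $W$. In the situation of the last assertion, we also arrange that on all geometric fibres the divisor $D$ of Lemma \ref{ample} stays an effective $\QQ$-divisor, $L_1-D$ is ample, and $Y\setminus\Supp D\to X$ is surjective.

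Let $s\in\Spec A$ be a closed point. Its residue field is finite, so Lemma \ref{descent-line} gives $n$ and the $M_j$ on the geometric fibre over $s$. In the situation of the last assertion, $M_1$ is numerically ample by Lemma \ref{ample}. So it is ample, by the Nakai--Moishezon criterion for algebraic spaces \cite[Theorem 3.11]{Ko1}.

Choose a discrete valuation ring dominating $A_s$; if $A$ is a field, take $A[[t]]$. Extend it to a complete discrete valuation ring $R$ whose residue field is algebraically closed and of cardinality greater than that of $k$. Then $\Omega$ has larger transcendence degree than $k$ over the fraction field of $A$, so $A\to\Omega$ extends to $k$. Base change along $A\to R$ gives (b) and (c).
\end{proof}

\subsection{The numerical lattice}\label{lattice}

\begin{Lemma}\label{chi}
For every perfect complex $P$ on $X$ and every $H\in\ND(X)$ there is a unique homomorphism $\chi_{P,H}\colon K_0(X)\to\QQ$ such that
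\begin{equation}\label{chi-def}
\chi_{P,H}(f_*\alpha)=\int_Y e^{f^*H}\ch(f^*P)\ch(\alpha)\td(Y)
\end{equation}
for all test morphisms $f\colon Y\to X$ and all $\alpha\in K_0(Y)$. In the situation of Proposition \ref{reduction}, for $H=n\sum a_jH_j$ with $a_j\in\ZZ$ we have
\begin{equation}\label{chi-sp}
\chi_{P_i,H}(E)=\chi\big(X_0,\ P_{i,0}\otimes M_1^{a_1}\otimes\dots\otimes M_\rho^{a_\rho}\otimes \spe (E_\Omega)\big).
\end{equation}
\end{Lemma}

\begin{proof}
Fix a surjective $f$ and apply Proposition \ref{reduction}, with $P$ among the $P_i$ and with $H_j$ spanning $\ND(X)$. Let $E=f_*\alpha$ and $H=n\sum a_jH_j$. By the projection formula, Subsection \ref{specialization} and the Riemann--Roch theorem on $Y$, the right hand sides of \eqref{chi-sp} and \eqref{chi-def} agree. So the right hand side of \eqref{chi-def} vanishes whenever $f_*\alpha=0$. Being polynomial in $H$, it then vanishes for all $H\in\ND(X)$. As $f_*$ is rationally surjective, this defines $\chi_{P,H}$. Comparing $f$ with $f\sqcup f'$ gives \eqref{chi-def} for any other test morphism $f'$. The same computation proves \eqref{chi-sp}.
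\end{proof}

We define $\Lambda_X$ as the quotient of $K_0(X)$ by the common kernel of all $\chi_{P,H}$. These functionals span a finite dimensional space, since their compositions with $f_*$ factor through the numerical Grothendieck group of $Y$. They are polynomial in $H$. So, if the $H_j$ span $\ND(X)$ and we take sufficiently many $P_i$, this space is spanned by finitely many of the integer valued functionals \eqref{chi-sp}. Thus $\Lambda_X$ is free of finite rank.

\begin{Remark}
Since $\chi_{P,0}(E)=\chi(P\otimes E)$, the lattice $\Lambda_X$ surjects onto the numerical Grothendieck group. By Lemma \ref{one-test} they coincide for smooth varieties. On a normal surface, \eqref{chi-def} for a resolution shows that the $\chi_{P,H}$ have the same span as the rank, the Euler characteristic and the Mumford products of $c_1$ with Weil divisors. So $\Lambda_X$ is the lattice of \cite[Section 4]{La}.
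\end{Remark}

\section{Proof of Theorem \ref{lifting}}

We use the notation of Subsection \ref{specialization}, so that $Z=Z_0\circ\spe$. The $\cP(\phi)$ are additive subcategories, and $\cP(\phi+1)=\cP(\phi)[1]$. By \eqref{semicont} there are no non-zero maps from $\cP(\phi)$ to $\cP(\phi')$ for $\phi>\phi'$, and a non-zero object has only non-zero reductions. So $Z$ is compatible with $\cP$. If $(Z_0,\cP_0)$ has the support property for $v_0$, then $(Z,\cP)$ has it for $v_0\circ\spe$. It remains to construct an HN filtration of a non-zero object $E\in D^b(X_K)$.

\medskip

\emph{Step 1: a minimal model.} For a model $\cE$ of $E$ let $A(\cE)$ be the first HN factor of $\iota^*\cE$, and consider the triple
$$\big(m(\iota^*\cE),\ \phi^+(\iota^*\cE),\ |Z_0(A(\cE))|\big).$$
We claim that these triples have a minimum for the lexicographic order. By (F), among models of bounded mass the first and third entries take finitely many values, and the second lies in finitely many cosets of $2\ZZ$. Moreover, fix a model $\cE'$. Then $\Hom(\iota^*\cE',\iota^*\cE)\ne0$ by \eqref{semicont}, so $\phi^+(\iota^*\cE)\ge\phi^-(\iota^*\cE')$. This proves the claim. Call a model \emph{minimal} if it attains the minimum, and let $\phi$ be the second entry of the minimal triple.

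\medskip

\emph{Step 2: elementary modifications.} Let $\cE_0$ be a minimal model. Given a minimal model $\cE_n$, put $A_n=A(\cE_n)$ and consider the triangle
$$A_n\xrightarrow{a_n}\iota^*\cE_n\to B_n,\qquad A_n\in\cP_0(\phi),\quad B_n\in\cP_0(<\phi).$$
Define a new model $\cE_{n+1}$ by the triangle $\cE_{n+1}\xrightarrow{u_n}\cE_n\to\iota_*B_n$. The octahedral axiom for $\iota^*\cE_n\to\iota^*\iota_*B_n\to B_n$, together with \eqref{counit}, gives a triangle
$$B_n\to\iota^*\cE_{n+1}\xrightarrow{q_n}A_n\qquad\hbox{with}\quad a_nq_n=\iota^*u_n .$$
By (T) we have $m(\iota^*\cE_{n+1})\le m(\iota^*\cE_n)$, and clearly $\phi^+(\iota^*\cE_{n+1})\le\phi$. By minimality both are equalities.

Let $T$ be the kernel of $q_na_{n+1}\colon A_{n+1}\to A_n$ in $\cP_0(\phi)$. The map $T\to\iota^*\cE_{n+1}$ factors through $B_n$, so it is zero. Then $T\to A_{n+1}$ factors through $B_{n+1}[-1]$, so $T=0$. Hence $|Z_0(A_{n+1})|\le|Z_0(A_n)|$, and minimality again forces equality. Thus $\cE_{n+1}$ is minimal and $q_na_{n+1}$ is an isomorphism. We continue for all $n$.

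\medskip

\emph{Step 3: passing to the limit.} We argue as in the proof of the derived Grothendieck existence theorem in \cite{SP}. Let $\cC$ be the homotopy limit of the $\cE_n$ in $D_{\rm qc}(\cX)$. We first show that the composition
\begin{equation}\label{limit}
\iota^*\cC\to\iota^*\cE_1\xrightarrow{q_0}A_0
\end{equation}
is an isomorphism. For a perfect complex $P$ on $\cX$ put $\Phi^j=\Hom(P,\iota_*(-)[j])$. Then
$$\Phi^j(\iota^*\cF)=\Hom\big(P\otimes(\iota_*\cO_{X_0})^\vee,\cF[j]\big)$$
for all $\cF\in D_{\rm qc}(\cX)$, so the Milnor sequence computes $\Phi^j(\iota^*\cC)$ from the inverse systems $\Phi^*(\iota^*\cE_n)$. By Step 2 these are pro-isomorphic to the constant systems $\Phi^*(A_n)$. So \eqref{limit} induces an isomorphism on each $\Phi^j$. Since perfect complexes generate $D_{\rm qc}(\cX)$ and $\iota_*$ is conservative, \eqref{limit} is an isomorphism.

Next we show that $\cC\in D^b(\cX)$. The complex $\RHom(P,\cC)=R\lim\RHom(P,\cE_n)$ is derived $t$-complete, because each term has finite cohomology modules over the complete ring $R$. Its derived reduction modulo $t$ is $\RHom(P,\iota_*A_0)$, whose total cohomology is finite dimensional. By the derived Nakayama lemma, $\RHom(P,\cC)$ has bounded and finitely generated cohomology.

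Now we use the following criterion \cite[More on Morphisms of Spaces, Characterizing pseudo-coherent complexes, II]{SP}. On a separated algebraic space of finite type over a noetherian ring $R$, an object $\cC\in D_{\rm qc}$ is pseudo-coherent if $\RHom(P,\cC)$ is pseudo-coherent over $R$ for every perfect $P$. So $\cC$ is bounded above and has coherent cohomology. Finally, $\cH^j(\cC)/t\cH^j(\cC)$ embeds into $\iota_*\cH^j(A_0)$. So for $j\ll0$ the support of $\cH^j(\cC)$ misses $X_0$, and it is empty by properness.

\medskip

\emph{Step 4: conclusion.} Let $\cB$ be the cone of $\cC\to\cE_0$. By Step 3 the reduction of this map is isomorphic to $a_0$, so $\iota^*\cB\simeq B_0$. We get a triangle $\cC_K\to E\to\cB_K$ with $\cC_K\in\cP(\phi)$ and $m(\iota^*\cB)<m(\iota^*\cE_0)$. By (F) we can use induction on the smallest mass of a reduction, so $\cB_K$ is zero or has an HN filtration. In the second case its first factor has a non-zero map to $\cB_K$. By \eqref{semicont}, the phase of this factor is at most $\phi^+(B_0)<\phi$. This gives an HN filtration of $E$. \qed

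\section{Stability conditions on numerically projective spaces}

\subsection{Change of the base field}

\begin{Lemma}\label{closure}
In Theorem \ref{lifting} assume that the residue field is algebraically closed. Then the same formulas, with models over finite extensions of $R$, define a stability condition on $D^b(X_\Omega)$. It is geometric if $(Z_0,\cP_0)$ is geometric.
\end{Lemma}

\begin{proof}
Theorem \ref{lifting} applies to every $\cX_{R'}$, with the same stability condition on the special fibre. Base change between these rings preserves reductions, hence semistability, phases and charges. Every object or morphism over $\Omega$ is defined over some $K'$, so the first assertion follows.

A point $x\in X(\Omega)$ extends to a section of some $\cX_{R'}$. So $\cO_x$ has a reduction $\cO_{x_0}$, and it is semistable of the common phase $\phi$ of the $\cO_{x_0}$. Let $A$ be a non-zero subobject of $\cO_x$ in $\cP(\phi)$, with a reduction $A_0\in\cP_0(\phi)$. By \eqref{semicont} there is a non-zero map $A_0\to\cO_{x_0}$. It is an epimorphism in $\cP_0(\phi)$, as $\cO_{x_0}$ is stable. So $|Z(A)|\ge|Z(\cO_x)|$, and $A=\cO_x$.
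\end{proof}

\begin{Lemma}\label{descent-field}
Let $k\subset\Omega$ be a field extension and $(Z,\cP)$ a stability condition on $D^b(X_\Omega)$. Then the charge $E\mapsto Z(E_\Omega)$ and the subcategories $\{E: E_\Omega\in\cP(\phi)\}$ define a stability condition on $D^b(X)$. It is geometric if $(Z,\cP)$ is geometric.
\end{Lemma}

\begin{proof}
By flat base change for $\Hom$, only the existence of HN filtrations needs a proof. By induction on the number of factors, it is enough to show the following for $E\in D^b(X)$: any triangle $A\to E_\Omega\to B$ with $\Hom(A,B[j])=0$ for all $j\le 0$ is defined over $k$.

There are a smooth affine $k$-variety $T$, a dominant point $\eta\in T(\Omega)$ and a triangle $\cA\to E_T\to\cB$ in $D^b(X\times T)$ whose fibre at $\eta$ is the given one. Consider the set
$$U=\{(s,s')\in T\times T:\ \Hom(\cA_s,\cB_{s'}[j])=0\hbox{ for all }j\le0\}.$$
Since $T$ is regular, the fibres $\cB_{s'}$ are uniformly bounded below. So the above groups do not change if we replace $\cA$ by a perfect complex that approximates it in sufficiently many degrees. They are then cohomology groups of the fibres of a perfect complex on $T\times T$. Hence $U$ is open.

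The set $U$ contains $(\eta,\eta)$, and $T\times T$ is irreducible. So for a general $s\in T(k)$ it also contains $(s,s)$, $(\eta,s)$ and $(s,\eta)$. Put $A'=(\cA_s)_\Omega$ and $B'=(\cB_s)_\Omega$. As $\Hom(A,B')=\Hom(A',B)=0$, there are maps $A\to A'$ and $A'\to A$ over $E_\Omega$. They are mutually inverse, because $\Hom(A,B[-1])=\Hom(A',B'[-1])=0$. So the given triangle is the base change of $\cA_s\to E\to\cB_s$.
\end{proof}

\subsection{Proof of Theorem \ref{main}, $(1)\Rightarrow(2)$}

Let $H_1\in\ND(X)$ be numerically ample and let $f$ be as in Lemma \ref{ample}. Choose $H_2,\dots,H_\rho$ spanning $\ND(X)$, and rescale so that all $f^*H_j$ are classes of line bundles. Choose perfect complexes $P_i$ such that the $\chi_{P_i,H}$ span $\Hom(\Lambda_X,\QQ)$. We include among them $\cO_X$, with the trivial model, and a classical generator $G$ of the category of perfect complexes.

Proposition \ref{reduction} gives a model whose special fibre $X_0$ carries an ample line bundle $M_1$. Take the stability condition of Theorem \ref{projective} for $(X_0,M_1)$. Lemmas \ref{closure} and \ref{descent-field} turn it into a geometric stability condition $(Z,\cP)$ on $D^b(X)$, with $Z(E)=Z_0(\spe E_\Omega)$. By \eqref{chi-sp}, $Z$ is a linear combination of the functionals $\chi_{\cO_X,aH_1}$. So it factors through $\Lambda_X$.

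If $E$ is semistable, then $E_\Omega$ has a semistable reduction $E_0$, and $Z(E)=Z_0(E_0)$. By Theorem \ref{projective}, each of the functionals \eqref{chi-sp} is bounded on such $E$ by a constant times $|Z(E)|$. Finitely many of them span $\Hom(\Lambda_X,\QQ)$, so the full support property holds.

Let $G_0$ be the reduction of $G$. By \eqref{semicont} and the mass-Hom bound on $X_0$, there is a constant $c$ such that
$$\dim\Hom(G,E)\le\dim\Hom(G_0,E_0)\le c|Z(E)|$$
for all semistable $E$. Summing over HN factors gives $\dim\Hom(G,E)\le c\,m(E)$ for all $E$. The perfect complexes satisfying such a bound form a thick subcategory. It contains $G$, so it contains all perfect complexes. \qed

\section{Numerical ampleness from stability conditions}

In this section $X$ is connected, and $\sigma=(Z,\cP)$ is a geometric stability condition with the full support property. We have $\chi_{P,H}(\cO_x)=\rk P$, so all $\cO_x$ have the same charge. Using the action of $\CC$ on stability conditions, we assume that $Z(\cO_x)=-1$ and $\cO_x\in\cP(1)$. Then the $\cO_x$ are simple objects of the heart $\cA=\cP(0,1]$. We put
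$$d=-\Re Z,\qquad r=\Im Z .$$

Below, $g\colon C\to X$ denotes a finite morphism from a smooth connected projective curve, and $N$ a line bundle on $C$. By \eqref{chi-def},
\begin{equation}\label{chi-curve}
\chi_{P,H}(g_*N)=\rk P\cdot\chi(N)+(\rk P\cdot H+c_1(P)).g_*C .
\end{equation}
The functional $r$ is a real linear combination of the $\chi_{P,H}$, and it vanishes on points. So there is a class $H_\sigma\in\ND(X)_\RR$ with $r(g_*N)=H_\sigma.g_*C$ for all $g$ and $N$. It is the Bayer--Macr\`i class of the family of skyscraper sheaves. Note also that $d(g_*N)=d(g_*\cO_C)+\deg N$.

\subsection{Sheaves on curves}

\begin{Lemma}\label{curves}
\begin{enumerate}
\item[\rm (a)] $\cP(>0)\subset D^{\le0}$.
\item[\rm (b)] For $B\in\cP(<1)$ there is a vector bundle $W$ on $C$ with $\Hom(g_*N,B)=\Hom(N,W)$ for all $N$.
\item[\rm (c)] $g_*N\in\cA$ and $H_\sigma.g_*C>0$.
\end{enumerate}
\end{Lemma}

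\begin{proof}
If $\cH^j(E)$ is the highest non-zero cohomology of $E$, then $E$ has a non-zero map to some $\cO_x[-j]\in\cP(1-j)$. This proves (a).

For (b), consider the right adjoint $g^!$ of $g_*$. The complex $g^!B$ is bounded below and has coherent cohomology. For $z\in C$ and $j\le0$ we have
$$\Hom(\cO_z,g^!B[j])=\Hom(\cO_{g(z)},B[j])=0 .$$
Let $\cH^q$ be the lowest non-zero cohomology of $g^!B$, and suppose that $q\le0$. Then $\cH^q$ has no torsion, so $0\ne\Ext^1(\cO_z,\cH^q)\subset\Hom(\cO_{g(z)},B[q+1])$ for all $z$. Hence $q=0$. So we can take $W=\cH^0(g^!B)$. Moreover, if $W\neq0$, then $\Hom(\cO_x,B[1])\ne0$ for all $x\in g(C)$.

If $B$ is stable of phase $\le0$, the last condition would force $B[1]\simeq\cO_x$ for all $x\in g(C)$, which is absurd. So $\Hom(g_*N,B)=0$ for such $B$, and $g_*N\in\cP(>0)$. By (a) we also have $g_*N\in\cP(\le1)$. If $H_\sigma.g_*C=0$, then all $g_*N$ lie in $\cP(1)$, so $d(g_*N)>0$. This fails for $\deg N\ll0$.
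\end{proof}

\begin{Proposition}\label{mass}
There is a constant $c$ such that for every $g\colon C\to X$ there is a line bundle $N$ with $m(g_*N)\le c\,H_\sigma.g_*C$.
\end{Proposition}

\begin{proof}
Consider the torsion pair $\cT=\cP[\frac12,1]$, $\cF=\cP(0,\frac12)$ in $\cA$. We have $d\ge0$ on $\cT$, and $d<0$ on non-zero objects of $\cF$. By Lemma \ref{curves}, the sequences
$$0\to g_*N(-z)\to g_*N\to\cO_{g(z)}\to0$$
are exact in $\cA$.

We first show that $g_*N\in\cT$ for some $N$. Fix $z\in C$, and for $n\ge0$ let $B_n$ be the maximal quotient of $g_*\cO_C(nz)$ in $\cF$. The induced map $\beta_n\colon B_n\to B_{n+1}$ has kernel in $\cF$, and its cokernel is $0$ or $\cO_{g(z)}$. So
$$d(B_{n+1})-d(B_n)=d(\coker\beta_n)-d(\ker\beta_n)\ge0,$$
with equality only if $\beta_n$ is an isomorphism. In particular $m(B_n)\le-d(B_0)+H_\sigma.g_*C$. By (F), $d(B_n)$ takes finitely many values, so $B_n$ is a fixed object $B$ for large $n$. By Lemma \ref{curves}(b), $\Hom(g_*\cO_C(nz),B)=0$ for $n\gg0$. Hence $B=0$.

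Since $d\ge0$ on $\cT$, we can now choose $N$ of minimal degree with $F=g_*N\in\cT$. Let $A\subset F$ be the first HN factor. As $A\in D^{\le0}$, the inclusion gives a non-zero map $\cH^0(g^*A)\to N$. So for some $z\in C$ the composition $A\to F\to\cO_{g(z)}$ is non-zero, and hence it is surjective in $\cA$. Its kernel $A'$ fits into an exact sequence
$$0\to A'\to g_*N(-z)\to F/A\to0 .$$
Here $F/A\in\cT$, while $g_*N(-z)\notin\cT$ by minimality. So $A'$ has a semistable quotient $Q$ with $d(Q)<0<r(Q)$. Pushing out, we get a quotient of $A$ with charge $Z(Q)-1$. Since $A$ is semistable, this gives
$$0\le\mu:=\frac{d(A)}{r(A)}\le\frac{d(Q)+1}{r(Q)}<\frac1{r(Q)} .$$
If $\mu\ge1$, it follows that $|Z(Q)|<2$. By (F) we then have $r(Q)\ge\delta$, where $\delta\in(0,1]$ depends only on $\sigma$. In all cases $\mu\le1/\delta$. Every HN factor of $F$ satisfies $0\le d\le\mu r$, so $m(F)\le(1+1/\delta)\,r(F)$.
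\end{proof}

\begin{Corollary}\label{interior}
For every $H\in\ND(X)$ the class $H_\sigma+\epsilon H$ is nef for $|\epsilon|\ll1$.
\end{Corollary}

\begin{proof}
Take $N$ as in Proposition \ref{mass}. By \eqref{chi-curve} we have $H.g_*C=(\chi_{\cO_X,H}-\chi_{\cO_X,0})(g_*N)$. By the full support property, its absolute value is at most a constant times $m(g_*N)\le c\,H_\sigma.g_*C$.
\end{proof}

\subsection{Proof of Theorem \ref{main}, $(2)\Rightarrow(1)$}

Assume that $\sigma$ has a mass-Hom bound. We show that $H_\sigma$ is numerically ample, which suffices by Lemma \ref{ample}. Let $f\colon Y\to V$ be an alteration of an integral closed subspace of dimension $n>0$. Choose $y\in Y$ isolated in its fibre and put $x=f(y)$. Approximating $\cO_x$, we find a perfect complex $P\in D^{\le0}$ with $\cH^0(P)=\cO_x$.

Let $\Gamma\subset Y$ be a curve through $y$, and let $C$ be its normalization. The induced map $g\colon C\to X$ is finite. The complex $g^*P$ is the direct sum of its shifted cohomology sheaves, and $\cH^0(g^*P)=\cO_{g^{-1}(x)}$ has length at least $\mult_y\Gamma$. So for $N$ as in Proposition \ref{mass} we have
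$$\mult_y\Gamma\le\dim H^0(C,g^*P\otimes N)=\dim\Hom(P^\vee,g_*N)\le c'\,m(g_*N)\le cc'\,f^*H_\sigma.\Gamma ,$$
where $c'$ does not depend on $\Gamma$. Put $\epsilon=1/cc'$, and let $\Theta$ be the exceptional divisor of the blow-up of $Y$ at $y$. By the above inequality, $f^*H_\sigma-\epsilon\Theta$ is nef on this blow-up. Its top self-intersection is therefore non-negative, which means that $(f^*H_\sigma)^n\ge\epsilon^n>0$.

\medskip

Now let $X$ be a smooth variety, and do not assume a mass-Hom bound. We use Kleiman's argument \cite{Kl}. Given $V$ of dimension $n>0$, the complement of an affine open subset of $X$ meeting $V$ is a divisor $D$, which meets $V$ and does not contain it. By Corollary \ref{interior}, $H_\sigma-\epsilon D$ is nef for some $\epsilon>0$. So $H_\sigma^n.V\ge\epsilon H_\sigma^{n-1}D.V>0$, by induction on $n$.

\subsection{The case of surfaces}

Let $\dim X\le2$, again without a mass-Hom bound. By Lemma \ref{curves}(c), it remains to exclude an integral surface $V\subset X$ with $H_\sigma^2.V=0$. Suppose that $V$ exists, and let $f\colon Y\to V$ be a resolution of singularities with $Y$ projective.

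For $H\in\ND(X)$, Corollary \ref{interior} gives $(f^*H_\sigma+\epsilon f^*H)^2\ge0$ for all small $\epsilon$ of either sign. So $f^*H_\sigma.f^*H=0$ and $(f^*H)^2\ge0$. By the Hodge index theorem, $f^*H$ is proportional to $f^*H_\sigma$. Thus $f^*\ND(X)$ is spanned by a nef line bundle $L$ with $L^2=0$, which has degree zero exactly on the curves contracted by $f$. By \eqref{chi-def} there are $w,w'\in\CC$ such that
\begin{equation}\label{charge}
Z(f_*\alpha)=-\chi(\alpha)+w\,L.c_1(\alpha)+w'\rk\alpha\qquad\hbox{for all }\alpha\in K_0(Y),
\end{equation}
and $\Im w>0$ by Lemma \ref{curves}(c).

Let $P$ be the Koszul complex, extended by zero, of two functions on $X$ that restrict to local coordinates at a general point of $V$. Then $\chi_{P,0}(f_*\alpha)=\rk\alpha$, and $\chi_{P,0}$ vanishes on points. By the deformation theorem of \cite{Br}, we can add to $Z$ a small imaginary multiple of $\chi_{P,0}$. The stability condition stays geometric (see \cite[Lemma 1.8(ii)]{NTT}), and in \eqref{charge} only $\Im w'$ changes. So we may assume that
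$$\beta=-\Im w'/\Im w\in\QQ\qquad\hbox{and}\qquad\beta\ne\tfrac12L.K_Y .$$
The contradiction will come from the next two lemmas. In them, slopes and stability on $Y$ are taken with respect to $L$. The first adapts a familiar construction of stable bundles on curves.

\begin{Lemma}\label{farey}
Every rational number is the slope of a semistable torsion free sheaf on $Y$.
\end{Lemma}

\begin{proof}
Call an open subset of $Y$ \emph{big} if it is obtained by removing the contracted curves and finitely many points. The degree $L.c_1$ is well defined for sheaves on big open sets, and it is positive on their non-zero effective divisors. Rescale it so that its image is $\ZZ$. It is enough to construct, for all coprime $a>0$ and $b$, a stable vector bundle of rank $a$ and degree $b$ on some big open set. We use induction on $a$, the case $a=1$ being clear.

Write $(a,b)=(a_1,b_1)+(a_2,b_2)$ with $a_i>0$ and $b_1a_2-b_2a_1=1$. Let $G_1$ and $G_2$ be the corresponding stable bundles on a big open set $U$. Extend $G_1^\vee\otimes G_2$ to a coherent sheaf $W$ on $Y$ and choose $y\in U$. The space $H^2_y(W)$ is infinite dimensional, while $H^2(Y,W)$ is finite dimensional. So some class in $H^1(Y\setminus y,W)$ has non-zero image in $H^2_y(W)$. It gives a non-split extension $0\to G_2\to G\to G_1\to0$ on $U\setminus y$. The extension stays non-split after removing finitely many points, because splittings extend over them.

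Put $\lambda=a\deg-b\rk$, so that $\lambda(G_1)=1$ and $\lambda(G_2)=-1$. For a subsheaf $G'\subset G$, let $G_2'=G'\cap G_2$ and let $G_1'$ be the image of $G'$ in $G_1$. If $G_2'\ne0$, then $\lambda(G_2')\le-1$ by stability of $G_2$. If $G_1'\ne 0$ has smaller slope than $G_1$, then
$$a_1\lambda(G_1')=a(a_1\deg G_1'-b_1\rk G_1')+\rk G_1'\le-a+a_1<0 .$$
Otherwise $G_1'=0$, or $G_1'=G_1$ away from finitely many points. So $\lambda(G')>0$ would give a splitting away from finitely many points. Hence $G$ is semistable, and it is stable because $a$ and $b$ are coprime.
\end{proof}

\begin{Lemma}\label{negative}
If $G$ is a semistable torsion free sheaf on $Y$ of slope $\beta$, then $d(f_*G)<0$.
\end{Lemma}

\begin{proof}
We first check that $\cP(\le0)\subset D^{\ge0}$. Let $B$ be stable of phase $\le0$ and not of the form $\cO_x[-1]$. Then $\Hom(\cO_x,B[j])=0$ for all $x$ and all $j\le1$. So the Grothendieck dual of $B$ lies in $D^{\le-2}$. The dualizing complex lies in $D^{\ge-2}$, so biduality gives $B\in D^{\ge0}$. Together with Lemma \ref{curves}(a), this shows that all sheaves lie in $\cP(-1,1]$. It also shows that the truncations of a sheaf to $\cP(>0)$ and $\cP(\le0)$ are a subsheaf and the corresponding quotient.

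Put $F=R^0f_*G$. The sheaf $R^1f_*G$ has finite length, so $r(F)=0$ by \eqref{charge}, and $d(f_*G)\le d(F)$. Let $T\subset F$ be the truncation to $\cP(>0)$, and let $G'\subset G$ be the subsheaf it generates. Then $T\subset R^0f_*G'$, and the quotient has dimension at most one. On sheaves of dimension at most one we have $r\ge0$, by Lemma \ref{curves}(c). So $r(T)\le r(f_*G')\le0$, by \eqref{charge} and semistability of $G$. Hence $T\in\cP(1)$.

If $T\ne0$, then its support is $V$, so it maps non-trivially to infinitely many of the simple objects $\cO_x$ of $\cP(1)$. This is impossible in a category of finite length. So $T=0$ and $F\in\cP(-1,0]$. Since $r(F)=0$, we get $F\in\cP(0)$ and $d(F)<0$.
\end{proof}

By Lemma \ref{farey} there is a semistable torsion free sheaf $G$ of slope $\beta$. As $L^2=0$, all the sheaves $G\otimes L^n$, $n\in\ZZ$, are semistable of slope $\beta$. By \eqref{charge} and the Riemann--Roch theorem,
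$$d(f_*(G\otimes L^n))=d(f_*G)+n\rk G\cdot(\beta-\tfrac12L.K_Y).$$
This is positive for a suitable $n$, which contradicts Lemma \ref{negative}. The proof of Theorem \ref{main} is complete. \qed

\subsection{Proof of Corollary \ref{examples}}

(a) A normal proper surface is numerically projective by \cite[Lemma 1.1]{La}: the pushforward of an ample divisor from a resolution is numerically ample. The same proof works for algebraic spaces. A product of numerically projective spaces is numerically projective, as one sees by taking the product of the test morphisms in Lemma \ref{ample}. The pullback of a numerically ample divisor by a finite morphism is numerically ample by definition. So Theorem \ref{main} applies.

(b) By Lemma \ref{one-test} and the Nakai--Moishezon criterion, a smooth proper variety is numerically projective if and only if it is projective.

(c) Let $F_1$ and $F_2$ be two fibres of a ruling of $\PP^1\times\PP^1$. Pinch $\PP^1\times\PP^1$ along a morphism $F_1\sqcup F_2\to C=\PP^1$ that has degree $j$ on $F_j$. By \cite{Fe} the result is an integral proper surface. Since $F_1$ and $F_2$ are numerically equivalent, every numerical divisor $H$ on it satisfies $H.C=2H.C$. So this surface is not numerically projective.

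Finally, by \cite{Sch} there is a normal proper complex surface $S$ with $\Pic S=0$. Part (a) applies to $S\times\PP^{n}$, which is not projective, and to $S^n$, whose Picard group is trivial by the seesaw theorem. \qed

\end{document}
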